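# Rational curves on smooth hypersurfaces: linear bounds in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbf P^n$ be any smooth hypersurface of degree $d$ over an algebraically closed field of any characteristic. We prove that $X$ is separably rationally connected if $n>3d$. For $n>2d$ we prove that the space of rational curves of degree $e$ on $X$ is irreducible of the expected dimension, for all $e$ in characteristic zero and for $e\ge 2d^2$ in general. This range of $n$ is optimal up to an additive constant. Finally, for $q$ a power of the characteristic, we prove that the Fermat hypersurface of degree $q+1$ is separably rationally connected whenever it is Fano.

## 1. Introduction

Let $k$ be algebraically closed of characteristic $p\ge0$, and let $X=\{F=0\}\subset\mathbf P^n_k$ be smooth of degree $d\ge2$. The condition $p\nmid d$ includes the case $p=0$. A map $g:\mathbf P^1\to X$ is *very free* if $g^*T_X$ is ample, and $X$ is *separably rationally connected* if such a map exists. We study two questions.

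**Is every smooth Fano hypersurface separably rationally connected?** This is known for general hypersurfaces [Z], for cubics, and for $p=0$ or $p>d$ [STZ, ST]. Beheshti, Mukhopadhyay and Riedl [BMR] proved it for $p\ge d$ and $n\ge2d-1$, in some cases with $p=d-1$, and for quartics with $n\ge12$. For $d\ge5$, to our knowledge, no lower bound on $n$ was known to suffice in all characteristics. For arbitrary smooth Fano varieties the answer is negative [WW].

The standard test case is the Fermat hypersurface of degree $q+1$ in $\mathbf P^{q+1}$, where $q$ is a power of $p$. Cheng [C] showed that its free curves have degree at least $q^{3/2}-q$. He noted that they exist for $q\le4$ and that none were known for $q\ge5$.

**Is $\operatorname{Mor}_e(\mathbf P^1,X)$ irreducible of the expected dimension $(n+1-d)e+n-1$?** For general $X$ over $\mathbf C$, see [HRS, RY]. For arbitrary smooth $X$ over $\mathbf C$, Beheshti and Riedl [BR] proved this when $n\ge(e+1)d-e$, and Yu [Y] determined the dimension for lines. Bounds independent of $e$ come from the circle method [BV]. Browning and Sawin [BS] obtained $n\ge2^{d-1}(2d-1)$ for $p=0$ or $p>d$. Building on work of Sawin [Sa], Hase-Liu reduced the number of variables in Birch's theorem over function fields to a quadratic function of $d$ [HL1]. For Waring's problem with $p>d$, he reached twice the degree [HL2].

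We prove linear bounds for both questions, for every smooth hypersurface.

**Theorem A.** *Suppose that $n\ge2d$, and that $n\ge2d+1$ if $p\mid d$. Let $e\ge1$ if $p=0$, and $e\ge2d^2$ if $p>0$. Then $\operatorname{Mor}_e(\mathbf P^1,X)$ is an irreducible local complete intersection of the expected dimension. It is reduced if $p\nmid d$.*

**Theorem B.** *Suppose that $n\ge3d$, and that $n\ge3d+1$ if $p\mid d$. Then $X$ is separably rationally connected. More precisely, for $e\ge3d^2$ the scheme $\operatorname{Mor}_e(\mathbf P^1,X)$ is integral and its general member is very free. If $n\ge6d-2$, the same holds for every $e\ge d$.*

**Theorem C.** *Let $q>1$ be a power of $p$ and let $n\ge q+1$. The Fermat hypersurface of degree $q+1$ in $\mathbf P^n$ contains a very free rational curve of degree $q^3-q+1$.*

The conclusion of Theorem A fails for $d\le n\le2d-3$, and the bound $e\ge d$ in Theorem B is optimal when $d=q+1$; see §4. Thus the superlinear growth found in [C] does not occur once $n\ge6d-2$. Theorem C answers a question of Shen [Sh, Question 1.4]. We do not settle separable rational connectedness for all smooth hypersurfaces in the remaining Fano range.

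**Method.** Following Pugin and Sawin (see [Sa]), and as in [HL1, HL2], we study the critical loci of linear combinations of the equations defining the space of curves. The main step, Proposition 2.1, shows that the general member of a $b$-dimensional family of such combinations has a critical locus of codimension at least about $nb/d$. We prove it by degenerating to a diagonal form with quadratic weights, a device reminiscent of Strassen's work on tensors [St]. A cohomological version of the circle method then gives Theorems A and B. Theorem C is independent, and is proved by an explicit smoothing of a curve with lines attached.

**Notation.** Put $V=k^{n+1}$. Let $W_m=H^0(\mathbf P^1,\mathcal O(m))$ be the space of polynomials in $t$ of degree at most $m$, and put $A_m=V\otimes W_m$. Let $M_e\subset A_e$ be the scheme defined by the $de+1$ equations $F(g)=0$. Then $\operatorname{Mor}_e(\mathbf P^1,X)$ is the open subscheme of the projectivization of $M_e$ on which $g$ has no base point.

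Let $E=\ker(\nabla F:V\otimes\mathcal O_X(1)\to\mathcal O_X(d))$, so that $T_X=E/\mathcal O_X$. For base-point-free $g\in M_e$,
$$H^1\big(\mathbf P^1,g^*E\otimes\mathcal O(-2)\big)=\operatorname{coker}\big(A_{e-2}\to W_{de-2},\ h\mapsto\nabla F(g)\cdot h\big).\tag{1}$$
If this group vanishes, then $g^*E$ is ample and $g$ is very free.

Set $\sigma=n+1$ if $p\nmid d$, and $\sigma=n$ if $p\mid d$. The cone $\{\nabla F=0\}$ meets $\{F=0\}$ only at the origin. Together with Euler's identity, this shows that it has codimension at least $\sigma$. Fix a subspace $V'\subset V$ of dimension $\sigma$ on which $\nabla F$ vanishes only at $0$.

We repeatedly use the following fact: a closed cone of codimension $\lambda$ meets any linear subspace in codimension at most $\lambda$.

## 2. Critical loci in families

Fix $c\in\{0,2\}$ and $e\ge c$. For $\alpha\in W_{de-c}^*$ define
$$Z(\alpha)=\{g\in A_e:\ \alpha(h\,\partial_iF(g))=0\text{ for all }h\in W_{e-c}\text{ and all }i\}.$$
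When $c=0$, this is the critical locus of $g\mapsto\alpha(F(g))$. Since $Z(\alpha)$ is a cone, its dimension is upper semicontinuous in $\alpha$. Hence
$$\Sigma_\lambda=\{\alpha:\operatorname{codim}Z(\alpha)\le\lambda\}$$
is a closed cone. Its formation commutes with extension of the ground field.

**Proposition 2.1.** *Let $\lambda\ge0$ and $b=\dim\Sigma_\lambda$.*

1. *If $e-c\ge d-2$, then $\lambda\ge\sigma b/(2d-1)$.*
2. *If $L\ge1$ is an integer with $L(d-1)\le e-c+1$, then $\lambda\ge(1-1/L)\,\sigma b/d$.*
3. *If $p=0$ and $c=0$, then $\lambda\ge\sigma b/d$.*

Put $\delta=d-1$. A *chain of length $r$* in a set $S$ of integers is a sequence of integer pairs $(j_\nu,m_\nu)$ with
$$0\le j_1<\dots<j_r\le e,\qquad 0\le m_1<\dots<m_r\le e-c,\qquad \delta j_\nu+m_\nu\in S.$$

**Lemma 2.2.** *There is a set $S\subset\{0,\dots,de-c\}$ with $|S|\ge b$ such that $\lambda\ge\sigma r$ whenever $S$ has a chain of length $r$.*

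*Proof.* **Choice of $S$.** Use the coordinates $\alpha_l=\alpha(t^l)$. Let $\mathcal A$ be a $b$-dimensional component of $\Sigma_\lambda$. Consider the closure of
$$\big\{\big((\varepsilon^{l^2}\alpha_l)_l,\varepsilon\big):\alpha\in\mathcal A,\ \varepsilon\ne0\big\}\subset W_{de-c}^*\times\mathbf A^1.$$
It is irreducible of dimension $b+1$ and contains the origin. Its fibre over $\varepsilon=0$ therefore has dimension $b$, and so contains a point with at least $b$ nonzero coordinates. Let $S$ be the set of indices of those coordinates.

Choose a formal arc in the closure through this point, not contained in the fibre. It gives a point $\alpha\in\Sigma_\lambda(K)$, where $K=\overline{k((s))}$. Normalize the valuation $v$ of $K$ by $v(\varepsilon)=1$. Then
$$v(\alpha_l)\ge-l^2\quad\text{for all }l,\qquad\text{with equality for }l\in S.\tag{2}$$

**Choice of weights.** Given a chain in $S$, define
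$$a_1=0,\qquad a_{\nu+1}=a_\nu+\tfrac12(j_{\nu+1}-j_\nu)(m_\nu+m_{\nu+1}),\qquad a'_\mu=j_\mu m_\mu-a_\mu.$$
Both sequences $j_\nu$ and $m_\nu$ increase strictly, so $a_\nu-a_\mu>(j_\nu-j_\mu)m_\mu$ for $\nu\ne\mu$. Thus $a_\nu+a'_\mu\ge j_\nu m_\mu$, with equality exactly when $\nu=\mu$. Define integers
$$w_\nu=\delta j_\nu^2+2a_\nu,\qquad u_\mu=m_\mu^2+2\delta a'_\mu.$$
Then $\delta w_\nu+u_\mu\ge(\delta j_\nu+m_\mu)^2$, again with equality exactly when $\nu=\mu$. Averaging over $\nu=\nu_1,\dots,\nu_\delta$ and using convexity of the square gives
$$w_{\nu_1}+\dots+w_{\nu_\delta}+u_\mu\ \ge\ (j_{\nu_1}+\dots+j_{\nu_\delta}+m_\mu)^2,\tag{3}$$
with equality exactly when $\nu_1=\dots=\nu_\delta=\mu$.

**A subspace avoiding $Z(\alpha)$.** Let $g=\sum_\nu g_\nu t^{j_\nu}$ be nonzero, with $g_\nu\in V'\otimes K$. The valuation of a vector is the least valuation of its coordinates. Rescale $g$ so that $v(g_\nu)\ge w_\nu$ for all $\nu$, with equality for some index $\mu$. Expand
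$$\varepsilon^{u_\mu}\,\alpha\big(t^{m_\mu}\partial_iF(g)\big)$$
in the coordinates of the $g_\nu$. By (2) and (3), every term has nonnegative valuation, and every term involving some $g_\nu$ with $\nu\ne\mu$ has positive valuation. So the expression has the same residue as
$$\varepsilon^{l^2}\alpha_l\cdot\partial_iF(\varepsilon^{-w_\mu}g_\mu),\qquad l=\delta j_\mu+m_\mu\in S.$$
The first factor is a unit. The vector $\varepsilon^{-w_\mu}g_\mu$ reduces to a nonzero vector of $V'$, so the second factor is a unit for some $i$. Hence $g\notin Z(\alpha)$.

The cone $Z(\alpha)$ thus meets a linear subspace of dimension $\sigma r$ only at the origin. Therefore $\lambda\ge\operatorname{codim}Z(\alpha)\ge\sigma r$. ∎

*Proof of Proposition 2.1.* We may assume $b\ge1$. Take $S$ as in the lemma.

(1) Since $e-c\ge\delta-1$, every $l\in S$ can be written as $\delta j+m$ with $0\le j\le e$ and $0\le m\le e-c$. If $m-j\ge d-1$, replace $(j,m)$ by $(j+1,m-\delta)$. If $m-j\le-d-1$, replace it by $(j-1,m+\delta)$. These moves stay in the allowed rectangle and change $m-j$ by $\mp d$. We may therefore arrange that $-d\le m-j\le d-2$. Pairs with a common value of $m-j$ form a chain, so there is a chain of length at least $b/(2d-1)$.

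(2) Choose $i\in\{0,\dots,d-1\}$ such that $J=\{j:dj+i\in S\}$ has at least $b/d$ elements. If $i=c=0$, the pairs $(j,j)$ with $j\in J$ form a chain. Otherwise $J\subset[0,e-1]$. One of the intervals $[a\delta,(a+1)\delta)$, for $0\le a<L$, contains at most $|J|/L$ elements of $J$. Discard these, and represent each remaining $dj+i$ by
$$(j,\ j+i)\quad\text{if }j<a\delta,\qquad\qquad(j+1,\ j+i-\delta)\quad\text{if }j\ge(a+1)\delta.$$
Both coordinates are nonnegative and increase strictly with $j$, and the first is at most $e$. In the first case, the second coordinate is at most $L\delta-1\le e-c$. In the second case, it is at most $j\le e-c$ when $j\le e-2$, and it equals $dj+i-\delta e\le e-c$ when $j=e-1$. We obtain a chain of length at least $(1-1/L)b/d$.

(3) Put $e_1=\lceil b/d\rceil-1$, so that $de_1+1\le b$ and $e_1\le e$. Let $\mathcal A$ be a $b$-dimensional component of $\Sigma_\lambda$, and let $T$ be its tangent space at a smooth point. The annihilator $T^\perp\subset W_{de}$ has dimension at most $d(e-e_1)$.

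In characteristic zero the Wronskian of a basis of $T^\perp$ is nonzero. So at a general $z\in k$, every nonzero element of $T^\perp$ vanishes to order less than $\dim T^\perp$. With $P=(t-z)^{e-e_1}$, this gives $T^\perp\cap P^dW_{de_1}=0$. Hence the linear map
$$\alpha\longmapsto\alpha'=\alpha(P^d\,\cdot\,)\in W_{de_1}^*$$
is surjective on $T$, and therefore dominant on $\mathcal A$.

We have $Z(\alpha)\cap PA_{e_1}\subset P\,Z(\alpha')$, where $Z(\alpha')\subset A_{e_1}$. Thus $\operatorname{codim}Z(\alpha')\le\lambda$ for a dense set of $\alpha'$, and by semicontinuity for all $\alpha'$. Take $\alpha'$ to be the sum of the evaluations at distinct points $z_0,\dots,z_{e_1}$. Then $Z(\alpha')$ is defined by $\nabla F(g(z_\nu))=0$ for all $\nu$. It follows that $\lambda\ge\sigma(e_1+1)\ge\sigma b/d$. ∎

## 3. A criterion for irreducibility

Fix a prime $\ell\ne p$. Cohomology is étale cohomology with coefficients in $\Lambda=\mathbf Z/\ell$, and we omit Tate twists. Besides weak Lefschetz, Poincaré duality and cycle classes, we use the following result.

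**Specialization theorem** [SGA7, Exp. I, Cor. 4.3]. *Consider a flat projective family of hypersurfaces of dimension $m$ over $k[[s]]$ with smooth generic fibre. Suppose that the singular locus of the special fibre has dimension at most $a$. Then the specialization map from $H^j$ of the special fibre to $H^j$ of the geometric generic fibre is bijective for $j>m+a+1$ and surjective for $j=m+a+1$.*

For $r\ge3$, call a form $\psi$ of degree $d$ on $\mathbf A^N$ *$r$-acyclic* if $Y=\{\psi=1\}$ is integral and
$$H^j_c(Y)=0\qquad\text{for }2N-r\le j\le2N-3.$$
The next proof follows the deformation argument in Katz's appendix to [Ho].

**Lemma 3.1.** *If the critical locus of $\psi$ has codimension at least $r\ge3$, then $\psi$ is $r$-acyclic.*

*Proof.* Note that $r\le N$. Write $Y=\overline Y\setminus Y_\infty$, where $\overline Y=\{\psi=y^d\}\subset\mathbf P^N$ and $Y_\infty=\{\psi=0\}\subset\mathbf P^{N-1}$. The projection $\overline Y\to\mathbf P^{N-1}$ is finite, so both hypersurfaces have singular locus of dimension at most $N-r-1$. In particular, $\overline Y$ and $Y$ are integral.

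Deform $\overline Y$ in a pencil to a smooth hypersurface transverse to $\{y=0\}$. For $\overline Y$, specialization is bijective in degrees at least $2N-r$ and surjective in degree $2N-r-1$. For $Y_\infty$, it is bijective in degrees at least $2N-r-1$. By the five lemma, $H^j_c(Y)$ is unchanged by the deformation for $j\ge2N-r$.

It remains to show that $H^j_c(Y)=0$ for $N\le j\le2N-3$ when $\overline Y$ is smooth and transverse to $\{y=0\}$. By weak Lefschetz and duality, the Gysin map $H^j(\overline Y)\to H^{j+2}(\mathbf P^N)$ is bijective for $j\ge N$ and surjective for $j=N-1$. Similarly, $H^j(Y_\infty)\to H^{j+2}(\mathbf P^{N-1})$ is bijective for $j\ge N-1$. These maps commute with restriction. Hence $H^j(\overline Y)\to H^j(Y_\infty)$ is bijective for $N\le j\le2N-3$ and surjective for $j=N-1$. This gives the vanishing. ∎

**Lemma 3.2.** *Let $\psi(g,h)=\psi_0(g)+\sum_ah_aG_a(g)$ be a form of degree $d$ on $\mathbf A^{N_0}\times\mathbf A^{N_1}$. Let $\lambda_0$ and $\lambda_1$ be the codimensions in $\mathbf A^{N_0}$ of the critical locus of $\psi_0$ and of the common zero locus $Z$ of the $G_a$. If $r=\max(\lambda_0,2\lambda_1)\ge3$, then $\psi$ is $r$-acyclic.*

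*Proof.* The critical locus of $\psi$ meets $\{h=0\}$ inside the critical locus of $\psi_0$, so it has codimension at least $\lambda_0$. If $r=\lambda_0$, apply Lemma 3.1.

Suppose that $r=2\lambda_1$, and put $N=N_0+N_1$. The open subset $Y'\subset Y$ lying over $\mathbf A^{N_0}\setminus Z$ is an $\mathbf A^{N_1-1}$-bundle over that set. Since $H^j_c(\mathbf A^{N_0}\setminus Z)=0$ for $2(N_0-\lambda_1)+2\le j<2N_0$, we get $H^j_c(Y')=0$ for $2N-r\le j\le2N-3$.

No component of the cone $Z$ lies in $\{\psi_0=1\}$, so $\dim(Y\setminus Y')\le N-\lambda_1-1$. Thus $Y\setminus Y'$ has no compactly supported cohomology in these degrees, and the vanishing holds for $Y$. The hypersurface $Y$ is integral because $Y'$ is a smooth, irreducible, dense open subset. ∎

**Proposition 3.3.** *Let $H$ be a vector space of dimension $R\ge1$, and let $\Phi:\mathbf A^N\to H$ be homogeneous of degree $d$. Suppose that $H^*\setminus0$ is a finite union of locally closed sets $\mathcal A$ of positive dimension such that $\alpha\circ\Phi$ is $(2\dim\mathcal A+1)$-acyclic for every $\alpha\in\mathcal A(k)$. Then the scheme $M=\Phi^{-1}(0)$ is irreducible of codimension $R$, and its multiplicity at the generic point is prime to $\ell$.*

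*Proof.* Put $U=\mathbf A^N\setminus M$ and $B=H^*\setminus0$, and let
$$\widetilde U=\{(g,\alpha):\alpha(\Phi(g))=1\}.$$
This is an $\mathbf A^{R-1}$-bundle over $U$, so it is smooth of dimension $N+R-1$. The projection $\pi:\widetilde U\to B$ has integral fibres of dimension $N-1$. It is therefore flat, and the trace $R^{2N-2}\pi_!\Lambda\to\Lambda$ is an isomorphism.

Let $i\le2N-3$. If $R^i\pi_!\Lambda$ has a nonzero stalk on $\mathcal A$, the hypothesis gives $i+2\dim\mathcal A\le2N-2$. Hence $H^a_c(B,R^i\pi_!\Lambda)=0$ whenever $a+i>2N-2$. By the Leray spectral sequence, the trace induces isomorphisms
$$H^j_c(\widetilde U)\xrightarrow{\ \sim\ }H_c^{j-2N+2}(B)\qquad(j\ge2N-1).$$
Traces are compatible with composition [SGA4, XVIII, 2.9], so the Poincaré dual of this map is $\pi^*$. Thus $\pi^*:H^i(B)\to H^i(\widetilde U)$ is bijective for $i\le2R-1$.

The map $\pi$ factors through $\{(y,\alpha)\in H\times H^*:\alpha(y)=1\}$, which is an affine-space bundle over both $H\setminus0$ and $B$. Consequently $\Phi^*:H^i(H\setminus0)\to H^i(U)$ is bijective for $i\le2R-1$. Equivalently,
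$$\Phi^*:H^i_{\{0\}}(H)\xrightarrow{\ \sim\ }H^i_M(\mathbf A^N)\qquad(i\le2R).\tag{4}$$

The scheme $M$ is nonempty, and each of its components has codimension at most $R$. Let $R'$ be the least of these codimensions. Then $H^{2R'}_M(\mathbf A^N)$ is free on the classes of the components of codimension $R'$. The left side of (4) is zero for $i<2R$ and is $\Lambda$ for $i=2R$. So $R'=R$, and there is exactly one component.

Finally, the class of the origin pulls back to $m[M_{\rm red}]$, where $m$ is the generic multiplicity of $M$ [SGA4½, Cycle, §2.3]. By (4) this class is nonzero, so $\ell\nmid m$. ∎

## 4. Proofs of Theorems A and B

Partition $W_{de-c}^*$ into *strata*: the origin, and the nonempty level sets of $\operatorname{codim}Z(\alpha)$ on its complement. The latter are locally closed and stable under scaling, so they have positive dimension. For a stratum, write $b$ for its dimension and $\lambda$ for the value of $\operatorname{codim}Z(\alpha)$ on it. The stratum lies in $\Sigma_\lambda$, so the inequalities of Proposition 2.1 apply.

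*Proof of Theorem A.* Take $c=0$. We have $\sigma\ge2d+1$. If $p=0$, apply part (3) of Proposition 2.1. If $p>0$, apply part (2) with $L=2d+2$, which is allowed because $e\ge2d^2$. In both cases, every nonzero stratum satisfies $\lambda>2b$.

By Lemma 3.1, Proposition 3.3 applies to $F:A_e\to W_{de}$ for every prime $\ell\ne p$. Thus $M_e$ is an irreducible complete intersection of codimension $de+1$, and its generic multiplicity $m$ has no prime factor other than $p$.

By Bézout's theorem, $m$ divides $d^{de+1}$. If $p\nmid d$, it follows that $m=1$. Then $M_e$ is reduced, being a generically reduced complete intersection.

Finally, $X$ contains a line because $d\le2n-3$. Covers of this line show that $\operatorname{Mor}_e(\mathbf P^1,X)$ is nonempty. ∎

*Proof of Theorem B.* In the first range, $\sigma\ge3d+1$ and $e\ge3d^2$, and we apply part (2) of Proposition 2.1 with $L=3d+2$. In the second range, $\sigma>3(2d-1)$ and $e\ge d$, and we apply part (1). In both ranges, and for both $c=0$ and $c=2$, every nonzero stratum satisfies $\lambda>3b$. In particular, as above, $M_e$ is an irreducible complete intersection whose general member has no base point.

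To detect freeness we use the auxiliary system of Browning and Sawin [BS]:
$$\Phi:A_e\times A_{e-2}\to W_{de}\oplus W_{de-2},\qquad\Phi(g,h)=\big(F(g),\ \nabla F(g)\cdot h\big).$$
Consider a product $\mathcal A_0\times\mathcal A_1\ne\{0\}$ of strata for $c=0$ and $c=2$, with invariants $(b_0,\lambda_0)$ and $(b_1,\lambda_1)$. We have
$$\max(\lambda_0,2\lambda_1)\ge\tfrac23(\lambda_0+\lambda_1)>2(b_0+b_1).$$
By Lemma 3.2, the form $(\alpha_0,\alpha_1)\circ\Phi$ is $(2b_0+2b_1+1)$-acyclic for every point of this product. Proposition 3.3 now gives
$$\dim\Phi^{-1}(0)=\dim M_e+\dim A_{e-2}-\dim W_{de-2}.$$
The fibre of $\Phi^{-1}(0)\to M_e$ over $g$ is the kernel of the linear map in (1). That map must therefore be surjective for general $g\in M_e$, and so a general $g$ is very free. Very free maps are smooth points of $\operatorname{Mor}_e(\mathbf P^1,X)$, so this irreducible local complete intersection is reduced. ∎

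**Sharpness.** Suppose that $d\le n\le2d-3$ and $p\nmid d$. The Fermat hypersurface contains a $\mathbf P^{r-1}$ with $r=\lfloor(n+1)/2\rfloor>n+1-d$. Maps into this subspace form a family of dimension $r(e+1)-1$, which exceeds the expected dimension for large $e$.

Now let $X$ be the Fermat hypersurface of degree $d=q+1$, in any dimension, and let $g$ have degree $1\le e<d$. The polynomials $\partial_iF(g)=g_i^q$ span a space of dimension at most $e+1$. The group (1) therefore has dimension at least
$$de-1-(e+1)(e-1)=e(d-e)\ge2.$$
If $g$ were very free, this dimension would be at most $h^1(\mathcal O(-2))=1$. So $X$ has no very free curve of degree less than $d$.

## 5. Proof of Theorem C

It suffices to treat $n=q+1$, since a very free curve in a smooth linear section is very free in the ambient hypersurface. On $V=k^{q+2}$ put
$$\beta(x,y)=x_0^qy_q+x_q^qy_{q+1}+x_{q+1}^qy_0+\sum_{i=1}^{q-1}x_i^qy_i.$$
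The matrix of $\beta$ is invertible. By the Lang–Steinberg theorem, it has the form $(Q^{(q)})^{\mathsf T}Q$, where $Q^{(q)}$ denotes the entrywise $q$-th power of an invertible matrix $Q$. We may therefore take $F(x)=\beta(x,x)$ as the Fermat equation. Then $\nabla F(x)\cdot y=\beta(x,y)$.

### Step 1: a criterion for very freeness

Let $g\in M_e$ have no base point. Then $g^*E$ has rank $q+1$ and degree $e$. For $j<q$, the Hasse derivative $D^j$ commutes with multiplication by $q$-th powers. Thus $\beta(g,D^jg)=D^j\beta(g,g)=0$, and $D^jg$ is a section of $g^*E$. Put
$$\omega_g=g\wedge D^1g\wedge\dots\wedge D^{q-1}g\ \in\ \textstyle\bigwedge^qV\otimes W_{qe}.$$
Suppose that $\omega_g\ne0$, and let $\zeta(g)\le qe$ be the degree of its zero divisor on $\mathbf P^1$. The saturation $E_g\subset g^*E$ of the subsheaf generated by these sections has rank $q$ and degree $\zeta(g)$. It is globally generated, since it is a bundle on $\mathbf P^1$ that is generically generated by sections.

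*If $\zeta(g)\le e$ and $q\nmid e$, then $g$ is very free.* Indeed, the line bundle $g^*E/E_g$ has nonnegative degree, so $g^*E$ is globally generated. As observed in [Sh, C], the bundle $E(-1)$ is a pullback under the $q$-power Frobenius. Every line bundle summand of $g^*E$ therefore has degree congruent to $e$ modulo $q$, and so has positive degree.

### Step 2: an initial curve and the lines to attach

Put $e_0=q^2-1$ and
$$f(t)=(1,t,\dots,t^{q-1},w(t),0),\qquad w(t)=-\sum_{i=1}^{q-1}t^{(q+1)i}.$$
This is a base-point-free element of $M_{e_0}$. At every $t\in k$, the vectors $f,D^1f,\dots,D^{q-1}f$ are linearly independent and have last coordinate zero.

For $z\in k$ and $v\in V$ with zeroth coordinate zero, consider the $q+1$ equations
$$\beta(v,v)=0,\qquad\beta(v,D^jf(z))=0\quad(0\le j\le q-2),\qquad\beta(f(z),v)=0.\tag{5}$$
Write $z=\tau^q$. The polynomial $\beta(v,f(t))$ has degree at most $q-1$. The middle equations say that it is a scalar multiple of $(t-z)^{q-1}=\sum_iz^{q-1-i}t^i$. Together with the last equation, they say exactly that $v$ is a multiple of
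$$v(\tau)=(0,\tau^{q-2},\dots,\tau,1,a(\tau),\tau^{q-1}),$$
where
$$a(\tau)=-w(\tau^q)^q\tau^{q-1}-\sum_{i=1}^{q-1}\tau^{q^2i+q-1-i}.$$
For $v\ne0$, the first equation of (5) becomes
$$\Theta(\tau):=a(\tau)^q\tau^{q-1}+\sum_{j=0}^{q-2}\tau^{(q+1)j}=0.$$
We have $\Theta(0)=1$ and $\deg\Theta=q^3e_0+e_0$. The derivative
$$(\tau\Theta)'=\sum_{j=0}^{q-2}(j+1)\tau^{(q+1)j}$$
is nonzero and has degree at most $e_0$. Hence $\Theta$ has at least $q^3e_0$ distinct roots, all nonzero.

Put $b=(q-1)e_0+1$ and choose distinct roots $\tau_1,\dots,\tau_b$. Set $\bar z_i=\tau_i^q$ and $\bar v_i=v(\tau_i)$. Each $\bar v_i$ has nonzero last coordinate.

### Step 3: the linearized equation

By the last equation of (5), there is a linear map
$$\mathcal L:A_{e_0}\oplus k^b\to W_{(q+1)e_0},\qquad(h,(c_i))\mapsto\beta\Big(f,\ h+\sum_i\frac{c_i\bar v_i}{t-\bar z_i}\Big).$$
We claim that it is surjective, even after any one $c_i$ is set to zero.

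Enlarge $V\otimes\mathcal O(e_0)$ by allowing a simple pole with residue in $k\bar v_i$ at each of the other $b-1$ points $\bar z_i$. Let $E'$ be the kernel of the surjection $\beta(f,\cdot)$ from this bundle to $\mathcal O((q+1)e_0)$. Then $E'$ has rank $q+1$ and degree $e_0+b-1=qe_0$.

A local section of $E'$ with vanishing last coordinate has no poles. Thus $E_f$ remains saturated in $E'$, and $E'/E_f$ is a line bundle of degree $qe_0-\zeta(f)\ge0$. It follows that $H^1(E')=0$, which proves the claim.

By the claim, no coordinate $c_i$ vanishes identically on $\ker\mathcal L$. Choose $(\bar h,(\bar c_i))\in\ker\mathcal L$ with every $\bar c_i\ne0$.

### Step 4: solving the equation exactly

Take as unknowns a scalar $\varepsilon$, distinct points $z_1,\dots,z_b$, vectors $v_1,\dots,v_b\in V$ with zeroth coordinate zero, and $h\in A_{e_0}$. Put
$$U=h+\sum_i\frac{v_i}{t-z_i},\qquad G=f+\varepsilon U.$$
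Then
$$\beta(G,G)=\varepsilon\beta(f,U)+\varepsilon^q\beta(U,f)+\varepsilon^{q+1}\beta(U,U).$$
Its partial fraction expansion has the following terms.

- The coefficient of $(t-z_i)^{-q-1}$ is $\varepsilon^{q+1}\beta(v_i,v_i)$.
- For $0\le j\le q-2$, the coefficient of $(t-z_i)^{j-q}$ is $\varepsilon^q\big(\beta(v_i,D^jf(z_i))+O(\varepsilon)\big)$.
- The coefficient of $(t-z_i)^{-1}$ is $\varepsilon\big(\beta(f(z_i),v_i)+O(\varepsilon)\big)$.
- The polynomial part lies in $W_{(q+1)e_0}$. Modulo $\varepsilon^2$, it is $\varepsilon$ times the polynomial part of $\beta(f,U)$.

Divide these expressions by $\varepsilon^{q+1}$, $\varepsilon^q$, $\varepsilon$ and $\varepsilon$ respectively, and let $\mathcal Y$ be their common zero locus. There are $1+b(q+2)+\dim A_{e_0}$ unknowns and $b(q+1)+\dim W_{(q+1)e_0}$ equations. Every component of $\mathcal Y$ therefore has dimension at least $1+\dim\ker\mathcal L$.

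The point $y_0$ given by $\varepsilon=0$, $z_i=\bar z_i$, $v_i=\bar c_i\bar v_i$ and $h=\bar h$ lies on $\mathcal Y$. By Step 2, near $y_0$ the set $\mathcal Y\cap\{\varepsilon=0\}$ is an open subset of $\ker\mathcal L$. So there is a formal arc in $\mathcal Y$ through $y_0$ along which $\varepsilon\ne0$.

Regard this arc as a point over the valuation ring $\mathcal O_K$ of $K=\overline{k((s))}$. Put $P=\prod_i(t-z_i)$ and $g=PG$. Then $g\in M_e(\mathcal O_K)$, where
$$e=e_0+b=qe_0+1=q^3-q+1,$$
and $g$ reduces to $\bar Pf$.

### Step 5: the new curve is very free

By the Leibniz rule, $\omega_g=P^q\omega_G$, and this reduces to $\bar P^q\omega_f$. We claim that $\omega_g(t_0)\ne0$ whenever $t_0\in\mathcal O_K$ reduces to one of the $\bar z_i$.

Write $G=\varepsilon v_i/(t-z_i)+\rho$. The Hasse derivatives of $\rho$ at $t_0$ are integral and reduce to those of $f$ at $\bar z_i$. Since $D^j(t-z_i)^{-1}=(-1)^j(t-z_i)^{-j-1}$ and $v_i\wedge v_i=0$, we have
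$$(t-z_i)^q\omega_G=(t-z_i)^q\omega_\rho+\varepsilon\omega',$$
where $\omega'(t_0)$ is integral and reduces to
$$\pm(f\wedge D^1f\wedge\dots\wedge D^{q-2}f)(\bar z_i)\wedge\bar c_i\bar v_i.$$
This vector and $\omega_f(\bar z_i)$ are linearly independent, because $\bar v_i$ has nonzero last coordinate. Hence $\omega'(t_0)$ and $\omega_\rho(t_0)$ are linearly independent over $K$. Since $\varepsilon\ne0$, the claim follows.

In particular, $g$ does not vanish at these points. It does not vanish at any other point of $\mathbf P^1(K)$, because its reduction does not. So $g$ has no base point.

Let $\Delta$ be a primitive binary form over $\mathcal O_K$ defining the zero divisor of $\omega_g$. Its reduction divides $\bar P^q\omega_f$ and, by the claim, is prime to $\bar P$. It therefore divides $\omega_f$, and so
$$\zeta(g)\le\zeta(f)\le qe_0<e.$$
Since $e\equiv1\pmod q$, Step 1 shows that $g$ is very free over $K$. The very free locus is thus a nonempty open subscheme of $\operatorname{Mor}_e(\mathbf P^1,X)$, and so it has a $k$-point. ∎

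## References

[BMR] R. Beheshti, S. Mukhopadhyay, E. Riedl, *Separable rational connectedness and $k$-plane sections of hypersurfaces*, arXiv:2512.15903.

[BR] R. Beheshti, E. Riedl, *Linear subspaces of hypersurfaces*, Duke Math. J. 170 (2021).

[BS] T. Browning, W. Sawin, *Free rational curves on low degree hypersurfaces and the circle method*, Algebra Number Theory 17 (2023).

[BV] T. Browning, P. Vishe, *Rational curves on smooth hypersurfaces of low degree*, Algebra Number Theory 11 (2017).

[C] R. Cheng, *Free curves in Fano hypersurfaces must have high degree*, arXiv:2404.17341.

[HL1] M. Hase-Liu, *Birch's theorem over function fields with quadratically many variables*, arXiv:2608.27285.

[HL2] M. Hase-Liu, *The asymptotic in Waring's problem over function fields beyond twice the degree*, arXiv:2609.11888.

[Ho] C. Hooley, *On the number of points on a complete intersection over a finite field*, with an appendix by N. Katz, J. Number Theory 38 (1991).

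[HRS] J. Harris, M. Roth, J. Starr, *Rational curves on hypersurfaces of low degree*, J. Reine Angew. Math. 571 (2004).

[RY] E. Riedl, D. Yang, *Kontsevich spaces of rational curves on Fano hypersurfaces*, J. Reine Angew. Math. 748 (2019).

[Sa] W. Sawin, *The asymptotic in Waring's problem over function fields via a singular locus in the circle method*, Geom. Funct. Anal. 36 (2026).

[SGA4], [SGA4½], [SGA7] *Séminaire de Géométrie Algébrique du Bois-Marie*, Lecture Notes in Math. 305, 569 and 288, Springer.

[Sh] M. Shen, *Rational curves on Fermat hypersurfaces*, arXiv:1111.5657.

[St] V. Strassen, *Relative bilinear complexity and matrix multiplication*, J. Reine Angew. Math. 375/376 (1987).

[ST] J. Starr, Z. Tian, *Separable rational connectedness and weak approximation in positive characteristic*, preprint, 2019.

[STZ] J. Starr, Z. Tian, R. Zong, *Weak approximation for Fano complete intersections in positive characteristic*, Ann. Inst. Fourier 72 (2022).

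[WW] J. Waldron, J. Witaszek, *An irregular smooth Fano fourfold in positive characteristic*, arXiv:2609.29924.

[Y] C. Yu, *Dimensions of Fano schemes of lines on hypersurfaces*, arXiv:2610.38812.

[Z] Y. Zhu, *Fano hypersurfaces in positive characteristic*, C. R. Math. 362 (2024).
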